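\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Contact Rigidity of Gorenstein Toric 5-Manifolds\\ and the Structures $Y^{p,q}$ on $S^2\times S^3$}
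\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the contact equivalence problem for toric contact 5-manifolds of Reeb type with vanishing first Chern class: two of them are contactomorphic only if they are isomorphic as toric contact manifolds. In particular $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic if and only if $(p,q)=(p',q')$, and the contactomorphism group of each has exactly one conjugacy class of 3-tori. This corrects the published statement that the contact type of $Y^{p,q}$ depends only on $p$.
\end{abstract}

\section{Introduction}

Toric contact manifolds of Reeb type were described by Boyer and Galicki \cite{BG}, and Lerman \cite{Ler1} classified all compact toric contact manifolds up to equivariant contactomorphism. The contact equivalence problem asks how much of this classification survives when the torus is forgotten. In general some of it is lost. Building on work of Karshon \cite{Kar}, Lerman \cite{Ler2} found circle bundles over Hirzebruch surfaces whose contactomorphism groups contain arbitrarily many non-conjugate 3-tori.

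We consider the \emph{Gorenstein} case, in which the action is of Reeb type and the contact bundle has $c_1=0$. In dimension five such a manifold $Y_P$ is encoded by a lattice polygon $P$, its \emph{toric diagram}, and it carries a Sasaki--Einstein metric \cite{FOW}. The best known examples are the structures $Y^{p,q}$ on $S^2\times S^3$ found in \cite{GMSW}, where $0<q<p$ are coprime. Abreu and Macarini \cite{AM} computed the contact homology of toric contact manifolds, and by \cite{AMM} its ranks are equivalent to the Ehrhart polynomial of $P$. They therefore see only the area of $P$ and its number of vertices, which for $Y^{p,q}$ amounts to $p$. Refinements using the fundamental group are given in \cite{AMM0}, and \cite{AMR} studies how far the ranks determine the diagram.

Boyer \cite[Theorem 1]{Boy}, and then Boyer and Pati \cite{BP}, stated that $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic exactly when $p=p'$, and that the contactomorphism group has at least $\phi(p)$ conjugacy classes of 3-tori. The inequivalence for $p\ne p'$ is correct, but the argument for equivalence in \cite[Section 4.2]{Boy} has a gap. It presents $Y^{p,q}$ as a circle orbibundle over a Hirzebruch surface branched along two disjoint sections, and it needs Karshon's symplectomorphism to carry these sections to the corresponding ones for $Y^{p,q'}$. The sections have self-intersection $\pm2q$ for odd $p$ and $\pm q$ for even $p$, so this is impossible when $q\neq q'$. We show that the conclusion itself fails, and we give the classification for all diagrams.

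\begin{maintheorem}\label{main}
Two Gorenstein toric contact $5$-manifolds $Y_P$ and $Y_{P'}$ are contactomorphic if and only if the diagrams $P$ and $P'$ are unimodularly equivalent. The contactomorphism group of $Y_P$ has exactly one conjugacy class of $3$-dimensional tori.
\end{maintheorem}

\begin{maincorollary}\label{cor}
The contact manifolds $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic if and only if $(p,q)=(p',q')$. More generally, a toric contact structure on $S^2\times S^3$ with $c_1=0$ is a reduction of $S^7$ with weights $(p_1,p_2,-p_3,-p_4)$, where $p_1+p_2=p_3+p_4$, and $\{\{p_1,p_2\},\{p_3,p_4\}\}$ is a complete invariant of its contact type.
\end{maincorollary}

The examples of Karshon and Lerman show that the hypothesis on $c_1$ cannot be dropped. We do not treat $c_1\ne0$ or higher dimensions.

The proof has two parts. A contactomorphism makes the torus of $Y_P$ act on the end of a crepant filling $W$ of $Y_{P'}$. In Section~\ref{floer} we show that this action at infinity already forces the quantum connection of $W$ to be the hypergeometric system of $P$. In Section~\ref{torelli} we prove a Torelli theorem, which recovers the diagram from that system. The first part uses only Hamiltonian Floer theory on a manifold with $c_1=0$, and no contact homology.

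For a torus acting on the whole manifold, the idea of deriving the hypergeometric system from Seidel elements \cite{Sei1,Rit2} is Iritani's \cite{Iri}. Floer cohomology of crepant fillings, and its filtration by slopes, were developed by McLean and Ritter \cite{MR} and by Ritter and \v Zivanovi\'c \cite{RZ}. Floer groups of contact Hamiltonians and their products are studied in \cite{MU,DUZ}. The new point here is that the action need not extend over the filling.

\section{A brief review of Gorenstein toric geometry}

\subsection{Toric diagrams}

Let $N=\Z^3$ and $T=N_\R/N$, and write $|w|$ for the last coordinate of $w\in N_\R$. A \emph{toric diagram} is a convex lattice polygon $P$ in the plane $|w|=1$ whose only boundary lattice points are its vertices $v_1,\dots,v_d$, listed cyclically. Two diagrams are \emph{unimodularly equivalent} if an automorphism of $N$ carries one to the other.

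Let $\sigma$ be the cone over $P$, and let $m_j\in N^*$ be the primitive inward normal to the facet spanned by $v_j,v_{j+1}$. Put $\cA=P\cap N$, and let $\cA^\circ$ be the set of interior lattice points. The set $\cA$ generates the monoid $\sigma\cap N$, and $N=\Z^\cA/L$, where $L$ is the lattice of linear relations among the points of $\cA$. With $\vol P$ denoting twice the area,
\begin{equation}\label{pick}
\vol P=2\,\#\cA^\circ+d-2,\qquad \sum_j\pr{m_j}{w}=|w|\vol P .
\end{equation}
Primed symbols always refer to $P'$.

The manifold $Y_P$ is the toric contact manifold whose moment cone is dual to $\sigma$. It has finite fundamental group and $b_2=d-3$. Every Gorenstein toric contact 5-manifold is of this form \cite{Ler1,AMM}. Complex conjugation reverses the co-orientation of $Y_P$, so we may assume that contactomorphisms preserve co-orientations.

\subsection{The hypergeometric system and its periods}

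Let $K\supset\C$ be a field and let $a\in(K^\times)^\cA$. We call $a$ \emph{generic} if the field $\C(a^L)$ generated by the monomials $a^\beta$, $\beta\in L$, has transcendence degree $\operatorname{rank}L$. Let $\cG_P(a)$ be the $K$-vector space with generators $e_w$, $w\in\sigma\cap N$, and relations
\begin{equation}\label{euler}
\sum_{v\in\cA}a_v\pr mv\,e_{w+v}+\pr mw\,e_w=0,\qquad m\in N^*.
\end{equation}
Every $\C$-derivation $\delta$ of $K$ acts on it by $\nabla_\delta e_w=\sum_v\delta(a_v)e_{w+v}$. This is a flat connection, and together with $e_0$ it is pulled back from $\C(a^L)$. The equations satisfied by $e_0$ form the Gelfand--Kapranov--Zelevinsky system with parameter zero. Its solutions are the functions $\Pi(a)$ that are invariant under $\operatorname{Hom}(N,\C^*)$ and satisfy
\begin{equation}\label{box}
\partial^\nu\Pi=\partial^{\nu'}\Pi\qquad\text{whenever }\nu,\nu'\in\Z_{\ge0}^\cA\text{ and }\nu-\nu'\in L .
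\end{equation}

By invariance we may set $a_{v_1}=a_{v_2}=a_{v_3}=1$, and so regard solutions as functions on
\[
B=\C^{\cA^\circ}\times(\C^*)^{d-3}.
\]
For $a\in B$ let $C_a\subset(\C^*)^2$ be the zero set of $f=\sum_va_vx^v$, where $v$ is read as a point of $\Z^2$. Let $\Delta\subset B$ be the locus where $C_a$ is singular. Since the edges of $P$ are primitive, $C_a$ is always transverse to the toric boundary.

We use the following results of Batyrev \cite{Bat} and Stienstra \cite{Sti}; see also \cite[Sections 3 and 4]{KM}. For generic $a$ we have $\dim\cG_P(a)=\vol P$, and $\nabla_\delta e_0=0$ if and only if $\delta$ annihilates $\C(a^L)$. On $B\setminus\Delta$ the solutions are exactly the \emph{periods}
\[
\int_\Gamma\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2},\qquad \Gamma\in H_2((\C^*)^2,C_a;\C).
\]

Some periods can be written down. Suppose that $|a_vx^v|$ exceeds the sum of the absolute values of the other terms of $f$ on some torus $|x|=\text{const}$. The mean of $\log(f/x^v)$ over that torus is
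\begin{equation}\label{tv}
t_v=\log a_v-\sum_{\beta\in L_v\setminus0}(-1)^{\beta_v}\frac{(-\beta_v-1)!}{\prod_{z\ne v}\beta_z!}\,a^\beta,
\qquad L_v=\{\beta\in L:\beta_z\ge0\text{ for }z\neq v\}.
\end{equation}
Every term of the sum has $\beta_v\le-2$, and for a vertex $t_v=\log a_v$. Differentiation under the integral gives \eqref{box}, and $t_v$ becomes invariant after subtracting a combination of $t_{v_1},t_{v_2},t_{v_3}$. So $t_v$ is a period on $B$.

\subsection{A crepant filling}\label{filling}

Suppose that $P'$ has an interior lattice point. For each such point $w$, the \emph{tent} $h_w$ is the smallest concave function on $P'$ that equals $1$ at $w$ and $0$ at the vertices. Perturb the values of $\sum_wh_w$ generically at the interior lattice points, and call the result $h$. Its upper convex hull defines a triangulation using all lattice points, in which every interior edge has an endpoint in $\cA'^\circ$.

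Let $W$ be the smooth toric 6-manifold with moment polyhedron $\{y:\pr yv\ge h(v),\ v\in\cA'\}$. Outside a compact set it is the symplectization of $Y_{P'}$, and $[\omega]$ is a compactly supported class. The manifold $W$ is simply connected and has $c_1=0$. Its cohomology is generated by $H^2$ and lies in degrees $0,2,4$, with total dimension $\vol P'$ and $b_2=\#\cA'-3$.

Choose a total order on the group $H_2(W;\Z)$ that refines the symplectic area. From now on $K$ is the field of series $\sum c_\beta Q^\beta$, $c_\beta\in\C$, with well-ordered support in this group. It contains the Novikov ring. Put $V=H^*(W;K)$, and let $H^k\subset V$ be the part of degree $k$. A class $X\in H^2(W;\C)$ defines the derivation $\partial_XQ^\beta=(X\cdot\beta)Q^\beta$, and we extend this $K$-linearly in $X$. The \emph{quantum connection} on $V$ is $\nabla_X=\partial_X+X\star$. It is flat and generated by $1$.

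\begin{lemma}\label{rigid}
\textup{(a)} The only subconnection of $V$ of codimension one is $H^2\oplus H^4$.

\textup{(b)} If a subconnection $\mathfrak s\subset\End V$ satisfies $\mathfrak s(1)\subset H^2$, then $\mathfrak s=0$.
\end{lemma}

\begin{proof}
Let $D_i$ be a basis of $H^2(W;\C)$, with derivations $\partial_i$. A derivative $\partial_iy$ has no constant term, and a series killed by all $\partial_i\partial_j$ is constant. The filtration by degree shows that $V$ and $\End V$ are successive extensions of trivial connections.

(a) The quotient is trivial, so the subconnection is the kernel of a flat functional $\pi$. Classes in $H^4(W;\C)$ are flat, so $\pi$ takes constant values on them. Constant terms in $\partial_i\partial_j\pi(1)=\pi(D_i\star D_j)$ give $\pi(H^4)=0$. Then $\pi(1)$ is constant, and $\pi(D_i)=\partial_i\pi(1)=0$.

(b) First, every flat section $s_0+s_2+s_4$ of $V$ lies in $H^4(W;\C)$. Indeed, constant terms give $s_0=0$, and then $s_2$ is constant with $s_2\cup D_i=0$ for all $i$. Every compact toric curve lies in a compact toric divisor, so $s_2$ vanishes on all these curves and is zero.

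If $\mathfrak s\neq0$, it contains a flat $\Xi\ne0$, which preserves $H^4(W;\C)$. Put $X=\Xi(1)$. Since $\nabla_i\nabla_jX=\Xi(D_i\star D_j)$ lies in $H^4$, we have $\partial_i\partial_jX=0$, and $X$ is constant. Thus $\Xi(D_i\star D_j)=\partial_X(D_i\star D_j)$. Constant terms give $\Xi(H^4)=0$, so $\partial_X(D_i\star D_j)=0$. A curve class has nonzero image in $H^4$, because it pairs positively with the compactly supported class $[\omega]$. Hence $X\cdot\beta=0$ for every $\beta\neq0$ with nonzero genus zero Gromov--Witten invariant.

An extremal ray of the Mori cone of $W$ is spanned by a $(-1,-1)$-curve, a fibre of a Hirzebruch surface, or a line in a projective plane \cite{Rei}. The invariants of these classes are $1$, $-2$ and $3$. The extremal rays span $H_2(W;\Q)$, so $X=0$. Since $1$ generates $V$, we get $\Xi=0$, a contradiction.
\end{proof}

\section{Floer cohomology of a toric end}\label{floer}

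In this section we fix $W$ as above and a contactomorphism $Y_P\to Y_{P'}$. It makes $T$ act on the end of $W$, with a homogeneous moment map $\mu$ taking values in the cone dual to $\sigma$. Fix a generic $\eta\in\Int\sigma$ and put $r=\pr\mu\eta$, scaled so that the end contains a neighbourhood of $\{r\ge1\}$.

\subsection{Slopes and walls}

The element $\exp\xi\in T$ has a fixed point on the end exactly when $\xi$ lies on a \emph{wall} $\pr{m_j}\xi\in\Z$. For $\xi$ on no wall, consider Hamiltonians equal to $\pr\mu\xi+\text{const}$ at infinity. Let $HF(\xi)$ be their $\Z$-graded Floer cohomology over $K$. Let $\cH(\xi)$ be its $S^1$-equivariant version, a graded module over $K[u]$ with $\deg u=2$. We use the following standard structures. For (F1) and (F2) see \cite{Rit1,Rit2,BO}. For (F3) and the connection in (F4) see \cite{Sei2} and \cite[Section 1.1]{LJ}.
\begin{itemize}
\item[(F1)] There is a long exact sequence $\cH(\xi)\xrightarrow{u}\cH(\xi)\to HF(\xi)$. For $\xi'-\xi\in\sigma$ there are continuation maps from $\xi$ to $\xi'$, compatible with all the structures listed here.
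\item[(F2)] There are associative, graded commutative products $HF(\xi)\otimes HF(\xi')\to HF(\xi+\xi')$, and $HF^k(-\xi)$ is dual to $HF^{6-k}(\xi)$.
\item[(F3)] For $X\in H^2$ there is an operator $u\nabla_X$ of degree 2 on $\cH(\xi)$. It obeys the Leibniz rule for $u\partial_X$ and reduces modulo $u$ to multiplication by $X$.
\item[(F4)] For small $\xi\in\Int\sigma$ we have $HF(\xi)=(V,\star)$ and $\cH(\xi)=V[u]$, with $u\nabla_X=u\partial_X+X\star$. The limit $\varinjlim HF(\xi)$ is the symplectic cohomology of $W$, which does not depend on the contact form at infinity.
\end{itemize}
This limit is zero. To see this, compute it with large multiples of a generic Reeb vector in the Lie algebra of the torus of $P'$, which acts on all of $W$. The only orbits are then the fixed points, and their degrees tend to $-\infty$.

The references use Hamiltonians proportional to $r$ at infinity. That assumption serves only to keep solutions in a compact set, and the following estimate replaces it. Let $\psi$ solve Floer's equation on a punctured surface. Suppose that near $\{r=r_0\}$ the almost complex structure is of contact type and the Hamiltonian 1-form is $\pr\mu\gamma$, with $\gamma$ an $N_\R$-valued 1-form. Each $\pr\mu\xi$ is homogeneous and its flow preserves $r$, so the proof of \cite[Lemma 7.2]{AS} applies. It bounds the energy on $S=\psi^{-1}\{r\ge r_0\}$ by
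\begin{equation}\label{energy}
0\le\mathcal E(\psi|_S)\le\mathfrak a(\text{output})-\sum\mathfrak a(\text{inputs})+\int_S\text{curvature}.
\end{equation}
Here $\mathfrak a(x)=\int(H\,dt-x^*\lambda)$ is the action, $\lambda$ is the Liouville form, and only orbits in $\{r>r_0\}$ are counted. For large $r_0$, and $d\gamma$ with values in $-\sigma$, this gives the required confinement.

If the segment from $\xi$ to $\xi+\varepsilon\eta$ meets no wall, the slope can be increased without creating orbits, and the continuation map is an isomorphism. By interleaving, the same holds for any continuation map within a chamber of the wall arrangement. A general continuation map factors into crossings of single walls. For $w\in N$ we write $w^+$ for the chamber containing $w+\varepsilon\eta$ for small $\varepsilon>0$.

\subsection{Crossing a wall}

Let $\xi$ lie on exactly one wall, with normal $m_j$. The vectors $v_j,v_{j+1}$ form a basis of $N\cap m_j^\perp$, so
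\[
\xi=w+\zeta,\qquad w\in N,\qquad\zeta=\alpha v_j+\alpha'v_{j+1},\qquad0<\alpha,\alpha'<1 .
\]
Write $\xi^\pm=\xi\pm\varepsilon\eta$ and $\zeta^\pm=\zeta\pm\varepsilon\eta$, with $\varepsilon$ small. If $\zeta$ is small, then $\xi^+$ lies in the chamber $w^+$.

Let $\kappa(r)$ equal $-r$ near $r=1$, have slope $1$ for large $r$, and have positive second derivative in between. On $\{r\ge1\}$ put $G=\pr\mu\zeta+\varepsilon\kappa(r)$. The first term is nonnegative and vanishes exactly on the cylinder $\mu^{-1}(\R_+m_j)$. So $G$ has a negative Morse--Bott minimum along a circle, and the points of this circle are its only 1-periodic orbits. Perturb $G$ near the circle so that only a minimum and a point of index one remain. The normal rotation numbers $\alpha,\alpha'$ lie in $(0,1)$, so these have Floer degrees $0$ and $1$.

Now extend
\[
H_w=\pr\mu w+G\circ\exp(-tw)
\]
from $\{r\geq1\}$ to $W$. It has slope $\xi^-$ near $r=1$ and slope $\xi^+$ at infinity. It has two orbits $\check x_w,\hat x_w$ in $\{r>1\}$, both of action close to $\min G<0$. Their degrees are $-2|w|$ and $1-2|w|$. Indeed, the circle generated by $w$ acts with weight $|w|$ on a trivialization of the canonical bundle of the end, and this trivialization is unique up to homotopy because $H^1(Y_P;\Z)=0$.

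\begin{lemma}\label{wall}
\textup{(a)} The orbits in $\{r<1\}$ span a subcomplex of the ordinary and of the equivariant Floer complex of $H_w$. Its inclusion is the continuation map from $\xi^-$ to $\xi^+$. In the quotient complex the ordinary differential vanishes, and the equivariant one is $\hat x_w\mapsto\pr{m_j}w\,u\,\check x_w$.

\textup{(b)} For $w=0$, the unit of $HF(\zeta^+)$ has nonzero image in the quotient.

\textup{(c)} Let $\zeta$ be small, and let $\theta\in HF(w_1^+)$ have image $\check x_{w_1}$ in the quotient. Multiplication by $\theta$ maps the long exact sequence of the crossing at $w_2$ to that at $w_1+w_2$. It sends $\check x_{w_2},\hat x_{w_2}$ to $c\check x_{w_1+w_2},c\hat x_{w_1+w_2}$, with the same $c\in K^\times$.
\end{lemma}

\begin{proof}
We apply \eqref{energy} with $r_0=1$.

(a) A cylinder with input in $\{r<1\}$ and output in $\{r>1\}$ would have negative energy on $S$. A cylinder with both ends in $\{r<1\}$ stays in $\{r\le1\}$. This proves the first two assertions. If both ends lie in $\{r>1\}$, the energy on $S$ tends to zero with the perturbation, so by Gromov compactness the solution stays near the circle of orbits. The quotient is therefore the local Floer complex of this circle, as in \cite{CFHW}. Composition with $\exp(-tw)$ identifies it with the Morse complex of the circle. Orientations are untwisted, since the linearized flow is complex linear in the normal directions. Loop rotation acts on the circle through $\exp(tw)$, with weight $\pr{m_j}w$. For a suitable orientation of the circle this gives the stated equivariant differential \cite{BO}.

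(b) We use the familiar argument for an under-twisted minimum, as in \cite{KL}. The unit counts planes for the 1-form $G\gamma$, where $d\gamma\le0$ and $\int d\gamma=-1$. If the output is the minimum $\check x_0$, then
\[
\mathcal E(\psi|_S)\le\min G+\int_S(G\circ\psi)\,d\gamma\le0 .
\]
So $G\circ\psi$ is locally constant on $S$, and $\psi$ is the constant plane. The same estimate for the Hessian of $G$ shows that the linearized operator is injective. It has index zero, so the constant plane is regular, and the coefficient of $\check x_0$ in the unit is $\pm1$.

(c) Use models $G_1,G_2$ with parameters $\varepsilon_1<\varepsilon_2$ for the inputs, and $G_1+G_2$ for the output. On the pair of pants choose closed 1-forms $\gamma_i$, equal to $dt$ at the output and at the $i$th input and zero at the other input. On $\{r\ge1\}$ use a small perturbation of the flat 1-form $\sum_i(\pr\mu{w_i}+G_i)\gamma_i$. Before perturbation, $\min(G_1+G_2)=\min G_1+\min G_2$, and both terms are negative. By \eqref{energy}, an output in $\{r>1\}$ forces both inputs to lie there. So multiplication by a cocycle representing $\theta$ is a map of short exact sequences.

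On the subcomplexes it is homotopic to the product of $\theta$ with $HF(w_2+\zeta^-)$. To see this, deform $\kappa$ in $G_2$ linearly to $-r$. Throughout the deformation, orbits of $G_2$ in $\{r>1\}$ have negative action, and those of $G_1+G_2$ have action less than $\min G_1$. By \eqref{energy}, none of them occurs in a broken solution contributing to the homotopy.

On the quotients, the solutions have small energy on $S$ and stay near the circle. The map $\exp\int(w_1\gamma_1+w_2\gamma_2)$ from the pair of pants to $T$ is well defined, and it transforms them into the solutions for $w_1=w_2=0$. These compute the cup product of the circle. The factor $c$ records the choice of cappings.
\end{proof}

\subsection{Seidel elements}

\begin{lemma}\label{even}
For $\xi\in\Int\sigma$ we have $HF^{\rm odd}(\xi)=0$. Each wall crossing inside $\Int\sigma$ is injective on $\cH$, with one-dimensional cokernel.
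\end{lemma}

\begin{proof}
Inside $\Int\sigma$ we have $\pr{m_j}w>0$ on each wall. The equivariant quotient complex in Lemma~\ref{wall}(a) then has one-dimensional cohomology, in even degree. Starting from $\cH(0^+)=V[u]$, induction shows that every $\cH(\xi)$ is even and gives the second assertion. By (F1), $HF^{\rm odd}(\xi)$ is the kernel of $u$ on $\cH(\xi)$. It therefore injects into $\varinjlim HF=0$.
\end{proof}

\begin{proposition}\label{seidel}
There are classes $\theta_w\in HF^{-2|w|}(w^+)$, $w\in N$, with $\theta_0=1$ and $\theta_w\theta_{w'}=\theta_{w+w'}$. They have the following properties.
\begin{itemize}
\item[\textup{(a)}] Multiplication by $\theta_w$ is an isomorphism $HF(\xi)\to HF(\xi+w)$ commuting with continuation maps. For every $j$ and small $\zeta$, the image of $\theta_w$ in the quotient of Lemma~\ref{wall} is nonzero.
\item[\textup{(b)}] Every $HF(\xi)$ is even, and is spanned by the images of the $\theta_w$ with $\xi-w\in\Int\sigma$.
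\item[\textup{(c)}] We have $\vol P=\vol P'$ and $\#\cA=\#\cA'$, and $\cA^\circ$ is nonempty.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Fix $j$, a small $\zeta$, and $w\in N\cap\Int\sigma$. The groups $HF(\pm w+\zeta^-)$ are even, by Lemma~\ref{even} and duality. So $\check x_w$ and $\check x_{-w}$ lift to classes in $HF(w^+)$ and $HF((-w)^+)$. By Lemma~\ref{wall}(c) their product is a nonzero element of $HF^0(0^+)=K$, so they are invertible. Do this for a basis of $N$ contained in $\Int\sigma$, and define $\theta_w$ multiplicatively. Its image in the quotient is nonzero by Lemma~\ref{wall}(c). The group $HF^{-2|w|}(w^+)\cong H^0$ is one-dimensional, so $\theta_w$ does not depend on $j$, up to a scalar.

(b) Evenness follows from Lemma~\ref{even} by translation. At a crossing $\xi=w+\zeta$, the cokernel of $HF(\xi^-)\to HF(\xi^+)$ has dimension at most one. For $w=0$ it is spanned by the unit, by Lemma~\ref{wall}(b). By (a) it is spanned in general by the image of $\theta_w$. Now fix a degree. For $w_0$ deep inside $\sigma$, the group $HF((-w_0)^+)$ vanishes in that degree. Follow a generic increasing path from $(-w_0)^+$ to $\xi$.

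(c) By (b), $\cH(\xi)$ is a free $K[u]$-module with reduction $HF(\xi)$. Take $w\in N\cap\Int\sigma$. The generators of $\cH(w^+)$ have the degrees of those of $\cH(0^+)$ lowered by $2|w|$. So $\cH(w^+)/\cH(0^+)$ has dimension $|w|\vol P'$. By Lemma~\ref{even} this is the number of walls crossed, which is $|w|\vol P$ by \eqref{pick}. Finally $d=d'$, since $b_2(Y_P)=d-3$, and \eqref{pick} gives the rest.
\end{proof}

\subsection{The quantum connection is hypergeometric}

\begin{theorem}\label{mirror}
There are a generic $a\in(K^\times)^\cA$ and an isomorphism $\cG_P(a)\to V$ that sends $e_0$ to $1$, sends each $e_v$, $v\in\cA$, into $H^2$, and carries $\nabla_{\partial_X}$ to $\nabla_X$.
\end{theorem}

\begin{proof}
For $v\in\cA$ let $S_v\in H^2$ be the image of $\theta_{-v}$ in $HF(0^+)$. By Proposition~\ref{seidel}(b) the $S_v$ span $H^2$. By (c) their relations form a space of dimension three.

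The class $\theta_w$ has lowest degree in $HF(w^+)$, so it has a unique lift $E_w\in\cH(w^+)$. We use the same symbol for its images under continuation. In $\cH(w^+)$ the class $E_{w-v}$ reduces to $S_v\theta_w$. An element of degree $2-2|w|$ that reduces to zero is a multiple of $uE_w$.

\emph{Step 1: linear relations.} Fix $j$ and a small $\zeta$, and let $\mathsf d$ be the Floer differential. By Proposition~\ref{seidel}(b), the class $[\mathsf d\hat x_0]\in HF^2(\zeta^-)$ can be written as $-\sum_{v\in\cA}A_v\theta_{-v}$. Rescale $\check x_w,\hat x_w$ by a common factor so that they are the products of $\theta_w$ with $\check x_0,\hat x_0$. By Lemma~\ref{wall}(c),
\[
[\mathsf d\hat x_w]=-\sum_vA_v\theta_{w-v}\quad\text{in }HF(w+\zeta^-),
\]
with the same coefficients for all $w$.

Represent $E_w$ by an equivariant cocycle. By Lemma~\ref{wall}(a), the cocycle $\mathsf d_{\rm eq}\hat x_w-\pr{m_j}wuE_w$ lies in the subcomplex, and it reduces to $\mathsf d\hat x_w$ modulo $u$. The group $HF(w+\zeta^-)$ vanishes in degrees $\le-2|w|$, by the long exact sequence and Proposition~\ref{seidel}(a). So the class of this cocycle is determined by its reduction, and equals $-\sum A_vE_{w-v}$. Pass to $\cH(w^+)$, do this for three independent $m_j$, and extend linearly. We obtain $A(m)\in K^\cA$, linear in $m\in N^*\otimes K$, such that
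\begin{equation}\label{rel}
\sum_vA_v(m)E_{w-v}=u\pr mwE_w\qquad\text{in }\cH(w^+),\text{ for all }w\in N .
\end{equation}
The map $A$ is injective, so its image is the whole space of relations among the $S_v$. Consequently
\begin{equation}\label{only}
\sum_vC_vE_{w-v}=0\ \text{ in }\cH(w^+)\quad\Longrightarrow\quad C=A(m)\text{ for some $m$ with }\pr mw=0 .
\end{equation}

\emph{Step 2: the coefficients.} Evaluate $\sum_{v,z}A_v(m)A_z(m')E_{w-v-z}$ by \eqref{rel} in the two possible orders. This gives
\[
\sum_v\bigl(A_v(m')\pr mv-A_v(m)\pr{m'}v\bigr)E_{w-v}=0
\]
for every $w$. By \eqref{only} the coefficients vanish. So $A_v(m)=a_v\pr mv$ for some $a_v\in K$.

\emph{Step 3: the connection.} Let $X=\sum_vX^vS_v\in H^2$. By (F3) there is a function $\varphi\colon N\to K$ with
\begin{equation}\label{conn}
u\nabla_XE_w=\sum_vX^vE_{w-v}+u\varphi(w)E_w .
\end{equation}
Apply $u\nabla_X$ to \eqref{rel}, simplify using \eqref{rel} and \eqref{conn}, and divide by $u$. The result is
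\[
\sum_v\pr mvC_vE_{w-v}=0,\qquad C_v=\partial_Xa_v-X^v-a_v\bigl(\varphi(w)-\varphi(w-v)\bigr).
\]
By \eqref{only} there is an endomorphism $\Lambda$ of $N\otimes K$ with $\Lambda w=0$ and $a_v\Lambda v=C_vv$ for all $v\in\cA$. If some $a_v$ were zero, the choice $X=S_v$ would give $C_v=-1$, which is impossible. So all $a_v$ are nonzero, and every $v\in\cA$ is an eigenvector of $\Lambda$. Since $\cA^\circ\ne\emptyset$, the set $\cA$ contains four points with no three collinear, and so $\Lambda$ is scalar. For $w\neq0$ it follows that $\Lambda=0$, that is,
\[
\varphi(w)-\varphi(w-v)=(\partial_Xa_v-X^v)/a_v .
\]
The same holds for $w=0$, as one sees from the parallelogram $0,z,z-v,-v$ with $z\in\cA\setminus\{v\}$. So $\varphi(w)=\varphi(0)+\pr mw$, where $a_v\pr mv=\partial_Xa_v-X^v$. With \eqref{rel}, equation \eqref{conn} becomes
\begin{equation}\label{conn2}
u\nabla_XE_w=\sum_v(\partial_Xa_v)E_{w-v}+u\varphi(0)E_w .
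\end{equation}

\emph{Step 4: conclusion.} Taking $w=0$ and reducing modulo $u$ gives $X=\sum_v(\partial_Xa_v)S_v$. If $\partial_X$ kills $\C(a^L)$, then $(\partial_Xa_v)_v$ lies in the image of $A$, and so $X=0$. As $\dim H^2=\operatorname{rank}L$, the point $a$ is generic.

For $w\in\sigma\cap N$, map $E_{-w}$ to $\cH(0^+)=V[u]$ and set $u=1$. By \eqref{rel}, the assignment $e_w\mapsto E_{-w}$ respects \eqref{euler}. By \eqref{conn2} its image is a subconnection containing $1$, so it is onto. Both spaces have dimension $\vol P$, so it is an isomorphism. No relation \eqref{euler} involves $e_0$. Hence the $E_{-w}$ with $w\ne0$ span a subconnection of codimension one, which is $H^2\oplus H^4$ by Lemma~\ref{rigid}(a). Thus $E_{-v}=S_v$, and \eqref{conn2} at $w=0$ gives $\varphi(0)=0$.
\end{proof}

\section{The periods determine the diagram}\label{torelli}

\subsection{An algebraic correspondence}

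\begin{definition}
The diagrams $P$ and $P'$ \emph{have the same periods} if there is an irreducible variety $Z$, with dominant generically finite maps to $B$ and $B'$, such that the two sheaves of periods pull back to the same sheaf of functions on a dense open subset of $Z$.
\end{definition}

\begin{proposition}\label{same}
If $Y_P$ and $Y_{P'}$ are contactomorphic and $P'$ has an interior lattice point, then $P$ and $P'$ have the same periods.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{mirror} to the given contactomorphism and to the identity of $Y_{P'}$. We get $\cG_P(a)\cong V\cong\cG_{P'}(a')$. So $V$ has two flat connections $\nabla^P$ and $\nabla^{P'}$, defined along all $\C$-derivations $\delta$ of $K$, and both restrict to the quantum connection along the $\partial_X$.

The difference $\Xi_\delta=\nabla^P_\delta-\nabla^{P'}_\delta$ is an endomorphism of $V$ with $\Xi_\delta(1)\in H^2$. Flatness gives $[\nabla_X,\Xi_\delta]=\Xi_{[\partial_X,\delta]}$. So the $\Xi_\delta$ form a subconnection of $\End V$, and it is zero by Lemma~\ref{rigid}(b).

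Put $k=\C(a^L)$ and $k'=\C(a'^{L'})$. A derivation $\delta$ kills $k$ if and only if $\nabla_\delta1=0$, and likewise for $k'$. In characteristic zero this means that $k$ and $k'$ have the same algebraic closure in $K$. Moreover, a differential operator of the field $kk'$ annihilates $e_0$ if and only if it annihilates $e_0'$. Take for $Z$ a model of a finite extension of $kk'$ containing the function fields of $B$ and $B'$.
\end{proof}

The rest of this section proves the following statement.

\begin{theorem}\label{tor}
Two toric diagrams with interior lattice points that have the same periods are unimodularly equivalent.
\end{theorem}

\subsection{Degenerations of periods}

\begin{lemma}\label{node}
Near a general point of any prime divisor in $B$, the periods have unipotent monodromy and are bounded on sectors. Those that extend holomorphically across the divisor include a system of local coordinates on $B$.
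\end{lemma}

\begin{proof}
At such a point $a$, the curve $C_a$ is smooth or has a single node, by biduality for the discriminant \cite[Chapter 1]{GKZ}. The first assertion is then the Picard--Lefschetz formula, since the period of the vanishing thimble vanishes on $\Delta$.

Chains $\Gamma$ with boundary in the smooth locus of $C_a$ have holomorphic periods. The derivative of such a period along a tangent vector $\dot f$ is, up to sign, the integral over $\partial\Gamma$ of the logarithmic 1-form
\[
\varpi=\operatorname{Res}\ \frac{\dot f}{f}\,\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}.
\]
Suppose that all these integrals vanish. Then the class of $\varpi$ comes from $H^1((\C^*)^2)$. A logarithmic form is determined by its class, so $\varpi$ is a combination of $dx_1/x_1$ and $dx_2/x_2$. Hence $\dot f$ is a linear combination of $f$, $x_1\partial_{x_1}f$ and $x_2\partial_{x_2}f$. Its coefficients at $v_1,v_2,v_3$ vanish, so $\dot f=0$.
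\end{proof}

For a function $h$ on $\cA$ and $v\in\cA^\circ$, define the bounded, possibly empty, polygon
\[
R_v(h)=\{\rho\in\R^2:h(v)+\pr v\rho\ge h(z)+\pr z\rho\text{ for all }z\in\cA\}.
\]

\begin{lemma}\label{growth}
Let $a(s)$, $0<s<s_0$, be a semialgebraic arc in $B\setminus\Delta$, with $|a_v(s)|\asymp s^{-h(v)}$ as $s\to0$. We allow $h(v)=-\infty$.

\textup{(a)} If $a(s)$ has no limit in $B$, then some period is unbounded along the arc.

\textup{(b)} The period of a flat class $\Gamma$ is
\[
\Bigl(\sum_vn_v\Area R_v(h)+o(1)\Bigr)\log^2s .
\]
The sum is over the $v\in\cA^\circ$ for which $R_v(h)$ has an interior point $\rho$, and $n_v$ is the intersection number of $\Gamma$ with the torus $|x|=s^{-\rho}$.
\end{lemma}

\begin{proof}
(a) If $h(v)\ne0$ at a vertex $v$, use $t_v=\log a_v$. Otherwise $\max h>0$, and we let $v$ be an extreme point of the set of maximizers. Then $R_v(h)$ has an interior point, and $t_v=\log a_v+o(1)$ is unbounded.

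(b) We may assume that $\Gamma$ is integral. By semialgebraic triviality \cite{Har}, it is represented for small $s$ by a semialgebraic family of compact chains $\Gamma_s$. On these chains $\log|x_i|=O(|\log s|)$. Expand the 2-form in terms of $d\log|x_i|$ and $d\arg x_i$. Each of the four resulting integrals is the integral of the degree of a semialgebraic map from $\Gamma_s$ to a surface, and these degrees are bounded uniformly in $s$. So the three terms that involve an argument are $O(|\log s|)$.

The remaining term is the integral over $\R^2$ of the degree of $(\log|x_1|,\log|x_2|)$. This degree is locally constant off the image of $C_{a(s)}$. That image lies within bounded distance of $|\log s|$ times the corner locus of $\max_z(h(z)+\pr z\rho)$. Away from this locus the degree is $n_v$ over $|\log s|R_v(h)$, and zero over the unbounded regions.
\end{proof}

\subsection{The correspondence is polynomial}

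Assume from now on that $P$ and $P'$ satisfy the hypotheses of Theorem~\ref{tor}. We write $a,a'$ for the coordinates of $B,B'$. Replace $Z$ by the normalization of $B'$ in the field $\C(a,a')$.

\begin{lemma}\label{poly}
There is a Laurent polynomial ring $\cU$ such that
\[
\cO(Z)=\cU[a_v:v\in\cA^\circ]=\cU[a'_w:w\in\cA'^\circ],
\]
both being polynomial rings in the indicated variables. Each unit of $\cU$ is a constant times a monomial with rational exponents in the vertex coordinates of $B$, and likewise for $B'$.
\end{lemma}

\begin{proof}
Along an arc approaching a general point of a prime divisor of $Z$, the periods of $P'$ are bounded, by Lemma~\ref{node}. By Lemma~\ref{growth}(a) the arc converges in $B$. Since $Z$ is normal, $\cO(B)\subset\cO(Z)$. By symmetry $Z$ is also the normalization of $B$, so both projections are finite.

At a general point of a prime divisor of $Z$, choose holomorphic periods that are coordinates on $B$. They are single-valued on $Z$. The local monodromy on $B'$ is unipotent, so they are single-valued on $B'$ too. Being bounded, they are holomorphic there. Hence $a$ is a holomorphic function of $a'$. As $a,a'$ generate the function field, $Z\to B'$ is unramified along the divisor.

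By purity of the branch locus $Z\to B'$ is \'etale, and by symmetry so is $Z\to B$. A connected finite \'etale cover of a product of an affine space and a torus is induced by an isogeny of the torus. This gives both descriptions of $\cO(Z)$, with $\cU$ the span of its units.
\end{proof}

A function $h'$ on $\cA'$ that vanishes at $v_1',v_2',v_3'$ assigns a weight to each monomial in the $a'_y$, where $a'_y$ has weight $h'(y)$. For generic $h'$, each element of $\cO(Z)$ has a unique \emph{leading monomial}, of largest weight. Fix $w\in\cA'^\circ$ and take
\begin{equation}\label{near}
h'=h_w+\varepsilon h_0 .
\end{equation}
Here $h_w$ is the tent, $h_0$ is a generic perturbation of $\sum_yh_y$ among functions vanishing at $v'_1,v'_2,v'_3$, and $\varepsilon>0$ is small. The induced triangulation of $P'$ uses all lattice points and refines the star of $w$. In particular, every interior edge has an endpoint in $\cA'^\circ$.

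\begin{lemma}\label{lead}
Up to units, the leading monomials of the $a_v$, $v\in\cA^\circ$, are the $a'_y$, $y\in\cA'^\circ$, in some order.
\end{lemma}

\begin{proof}
On a small ball $\Omega$ of weights around $h'$, the triangulation is constant. So are the leading monomials of all $a_v$, $v\in\cA$, and of equations for the two discriminants. The weights of the leading monomials of the $a_v$ define a linear map $h=\ell(h')$. After passing to a smaller ball inside $\Omega$, the set of $v$ for which $R_v(\ell(h'))$ has an interior point is also constant. We claim that $\ell$ is injective.

Fix $y\in\cA'^\circ$. For $h'\in\Omega$ and small $s$, consider the point of $Z$ with $a'_y=-s^{-h'(y)}$ and $a'_z=s^{-h'(z)}$ for $z\ne y$, taking positive roots of the vertex coordinates. The set $\{x\in\R_{>0}^2:f'(x)\le0\}$ is a compact disc with boundary on the curve $f'=0$. Its period is $(\Area R'_y(h')+o(1))\log^2s$. This function is also the period of a class $\Gamma$ for $P$, flat over the contractible space of parameters $(h',s)$. Lemma~\ref{growth}(b), applied for rational $h'$, and continuity give
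\[
\Area R'_y(h')=\sum_vn_v\Area R_v(\ell(h'))\qquad\text{on }\Omega .
\]
The intersection numbers $n_v$ are independent of $h'$, since the tori that define them move continuously in the complement of the curve.

Thus $\Area R'_y$ is constant in the direction of any $\dot h\in\ker\ell$. Let $z$ be a neighbour of $y$ in the triangulation. The derivative of $\Area R'_y$ with respect to $h'(z)$ is minus the lattice length of the side dual to the edge $yz$. This length is the change of slope of $h'$ across that edge, a linear function of $h'$. So the piecewise linear extension of $\dot h$ does not bend across $yz$. Every interior edge is of this form for some $y$, so $\dot h$ is affine, and hence zero.

It follows that the leading monomials of the $a_v$, $v\in\cA^\circ$, are multiplicatively independent modulo units. The leading monomial of any element of $\cU[a_v]$ is therefore a product of these and a unit. Since $\cU[a_v]=\cU[a'_y]$, they generate the free monoid on the $a'_y$ modulo units, and so they are its basis.
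\end{proof}

\subsection{Proof of Theorem~\ref{tor}}

\emph{The correspondence is affine.} The tent $h_w$ equals $1$ at $w$, vanishes at the vertices, and lies strictly between $0$ and $1$ at the other interior points. For small $\varepsilon$ in \eqref{near}, a leading monomial has maximal $h_w$-weight. By Lemma~\ref{lead}, exactly one $a_v$ has $h_w$-weight $1$, and the others have smaller weight. So $a'_w$ occurs only in this $a_v$, and only in monomials of the form $(\text{unit})\cdot a'_w$.

This holds for every $w$. The $a_v$ are thus affine functions of the $a'_w$ over $\cU$, and the linear part is an invertible matrix with one nonzero entry in each column. Hence there is a bijection $v\leftrightarrow w$ between interior points such that
\[
a_v=c_wa'_w+b_w,\qquad c_w\in\cU^\times,\quad b_w\in\cU .
\]

\emph{The correspondence is monomial.} For such a pair consider the period $\Pi=t_v-t'_w-\log c_w$, defined for large $|a'_w|$. By \eqref{tv} it is a power series in $1/a'_w$ without constant term, and the coefficient of $1/a'_w$ is $b_w/c_w$. We claim that $\Pi=0$.

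Restore the three normalized coordinates by invariance, so that the monomials of $\Pi$ are $a'^\beta$ with $\beta\in L'_\Q\setminus0$. For $h'$ as in \eqref{near} their weights tend to $-\infty$. If $\Pi\neq0$, there is therefore a leading monomial $a'^\beta$. The support $\tau$ of $\beta$ is linearly dependent, so it is not a face of the triangulation. Write $\sum_{z\in\tau}z=\sum\nu_zz$, with nonnegative integers $\nu_z$ supported on one triangle. By concavity, $\sum\nu_zh'(z)>\sum_{z\in\tau}h'(z)$. The monomial $\partial^\tau a'^\beta$ is nonzero, and it has larger weight than every term of $\partial^\nu\Pi$. This contradicts \eqref{box}.

So $\Pi=0$ and $b_w=0$, for every $w$. Consequently
\[
a^\beta=\chi(\beta)\,a'^{\vartheta(\beta)},\qquad\beta\in L,
\]
for a character $\chi$ of $L$ and a linear isomorphism $\vartheta\colon L_\Q\to L'_\Q$ with $\vartheta(\beta)_w=\beta_v$.

\emph{The diagrams agree.} Fix one pair $v\leftrightarrow w$. Comparing coefficients in $t_v-\log a_v=t'_w-\log a'_w$ gives $\vartheta(L_v)=L'_w$ and
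\[
\prod_{z\ne v}\beta_z!=\chi(\beta)\prod_{y\neq w}\vartheta(\beta)_y!\qquad\text{for }\beta\in L_v .
\]
Apply this to $(n+1)\beta$ and to $n\beta$, and divide. We get an identity of polynomials in $n$. On the left the roots are the numbers $-i/\beta_z$ with $1\le i\le\beta_z$, and similarly on the right. The root nearest to zero determines the largest $\beta_z$. Removing the corresponding factors and repeating, we find that the positive entries of $\beta$ and $\vartheta(\beta)$ agree as multisets. Since $\#\cA=\dim Z+3=\#\cA'$, the vector $\vartheta(\beta)$ is a permutation of $\beta$.

The point $v$ is interior, so $L_v$ spans a cone of full dimension and is Zariski dense in $L_\C$. There are only finitely many bijections $\cA\to\cA'$, so one of them induces $\vartheta$. It gives an isomorphism $\Z^\cA/L\to\Z^{\cA'}/L'$ carrying $\cA$ to $\cA'$, which is a unimodular equivalence. \qed

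\section{Toric contact structures on $S^2\times S^3$ and other 5-manifolds}

\subsection{Proof of Theorem~\ref{main}}

Equivalent diagrams give isomorphic toric contact manifolds by \cite{Ler1}. Conversely, suppose that $Y_P$ and $Y_{P'}$ are contactomorphic. If neither diagram has an interior lattice point, each is a unimodular triangle or a unit parallelogram, and $b_2$ distinguishes these. Otherwise we may assume that $P'$ has an interior lattice point. Then so does $P$, by Proposition~\ref{seidel}(c). Proposition~\ref{same} and Theorem~\ref{tor} show that the diagrams are equivalent.

Now let $T_1$ be any 3-torus in the contactomorphism group of $Y_P$. By Lerman's classification \cite{Ler1}, a toric contact 5-manifold that is not of Reeb type has infinite fundamental group. So the action of $T_1$ is of Reeb type, and it is Gorenstein because $c_1=0$. Its diagram is equivalent to $P$ by what we have just proved. The resulting isomorphism of toric contact manifolds is a contactomorphism of $Y_P$ that conjugates $T_1$ to $T$. \qed

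\subsection{Circle reductions of $S^7$}

\begin{proof}[Proof of Corollary~\ref{cor}]
A Gorenstein toric contact structure on $S^2\times S^3$ has a diagram with four vertices, and these generate $N$ because the manifold is simply connected. Order them so that $\{v_1,v_2\}$ and $\{v_3,v_4\}$ are the diagonals. They satisfy a unique primitive relation
\[
p_1v_1+p_2v_2=p_3v_3+p_4v_4,\qquad p_i>0,\qquad p_1+p_2=p_3+p_4 .
\]
The manifold is the contact reduction of $S^7$ with weights $(p_1,p_2,-p_3,-p_4)$. The diagram determines $\{\{p_1,p_2\},\{p_3,p_4\}\}$. Conversely, these data determine the diagram, since $N=\Z^4/\Z(p_1,p_2,-p_3,-p_4)$. Now apply Theorem~\ref{main}. For $Y^{p,q}$ the two pairs are $\{p-q,p+q\}$ and $\{p,p\}$.
\end{proof}

Thus for fixed $p$ the $\phi(p)$ Sasaki--Einstein metrics of \cite{GMSW} belong to $\phi(p)$ different contact structures on $S^2\times S^3$, although all of them have $c_1=0$ and the same contact Betti numbers. The first such pair is $Y^{3,1}$ and $Y^{3,2}$.

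\begin{thebibliography}{99}\small

\bibitem{AS} M.~Abouzaid, P.~Seidel, An open string analogue of Viterbo functoriality, \emph{Geom. Topol.} 14 (2010).

\bibitem{AM} M.~Abreu, L.~Macarini, Contact homology of good toric contact manifolds, \emph{Compos. Math.} 148 (2012).

\bibitem{AMM0} M.~Abreu, L.~Macarini, M.~Moreira, On contact invariants of non-simply connected Gorenstein toric contact manifolds, \emph{Math. Res. Lett.} 29 (2022).

\bibitem{AMM} M.~Abreu, L.~Macarini, M.~Moreira, Contact invariants of $\Q$-Gorenstein toric contact manifolds, the Ehrhart polynomial and Chen--Ruan cohomology, \emph{Adv. Math.} 429 (2023).

\bibitem{AMR} M.~Abreu, L.~Macarini, A.~Rocha-Neves, Contact flexibility and rigidity for toric Gorenstein prequantizations and Ehrhart theory of toric diagrams, arXiv:2604.23848.

\bibitem{Bat} V.~Batyrev, Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori, \emph{Duke Math. J.} 69 (1993).

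\bibitem{BO} F.~Bourgeois, A.~Oancea, $S^1$-equivariant symplectic homology and linearized contact homology, \emph{Int. Math. Res. Not.} (2017).

\bibitem{Boy} C.P.~Boyer, Completely integrable contact Hamiltonian systems and toric contact structures on $S^2\times S^3$, \emph{SIGMA} 7 (2011), 058.

\bibitem{BG} C.P.~Boyer, K.~Galicki, A note on toric contact geometry, \emph{J. Geom. Phys.} 35 (2000).

\bibitem{BP} C.P.~Boyer, J.~Pati, On the equivalence problem for toric contact structures on $S^3$-bundles over $S^2$, \emph{Pacific J. Math.} 267 (2014), arXiv:1204.2209.

\bibitem{CFHW} K.~Cieliebak, A.~Floer, H.~Hofer, K.~Wysocki, Applications of symplectic homology II, \emph{Math. Z.} 223 (1996).

\bibitem{DUZ} D.~Djordjevi\'c, I.~Uljarevi\'c, J.~Zhang, Quantitative contact Hamiltonian dynamics, arXiv:2507.13234.

\bibitem{FOW} A.~Futaki, H.~Ono, G.~Wang, Transverse K\"ahler geometry of Sasaki manifolds and toric Sasaki--Einstein manifolds, \emph{J. Differential Geom.} 83 (2009).

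\bibitem{GMSW} J.P.~Gauntlett, D.~Martelli, J.~Sparks, D.~Waldram, Sasaki--Einstein metrics on $S^2\times S^3$, \emph{Adv. Theor. Math. Phys.} 8 (2004).

\bibitem{GKZ} I.M.~Gelfand, M.M.~Kapranov, A.V.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{Har} R.~Hardt, Semi-algebraic local-triviality in semi-algebraic mappings, \emph{Amer. J. Math.} 102 (1980).

\bibitem{Iri} H.~Iritani, Shift operators and toric mirror theorem, \emph{Geom. Topol.} 21 (2017).

\bibitem{Kar} Y.~Karshon, Maximal tori in the symplectomorphism groups of Hirzebruch surfaces, \emph{Math. Res. Lett.} 10 (2003).

\bibitem{KL} E.~Kerman, F.~Lalonde, Length minimizing Hamiltonian paths for symplectically aspherical manifolds, \emph{Ann. Inst. Fourier} 53 (2003).

\bibitem{KM} Y.~Konishi, S.~Minabe, Local B-model and mixed Hodge structure, arXiv:0907.4108.

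\bibitem{Ler1} E.~Lerman, Contact toric manifolds, \emph{J. Symplectic Geom.} 1 (2003).

\bibitem{Ler2} E.~Lerman, Maximal tori in the contactomorphism groups of circle bundles over Hirzebruch surfaces, \emph{Math. Res. Lett.} 10 (2003).

\bibitem{LJ} T.~Liebenschutz-Jones, Shift operators and connections on equivariant symplectic cohomology, arXiv:2104.01891.

\bibitem{MR} M.~McLean, A.F.~Ritter, The McKay correspondence for isolated singularities via Floer theory, \emph{J. Differential Geom.} 124 (2023).

\bibitem{MU} W.J.~Merry, I.~Uljarevi\'c, Maximum principles in symplectic homology, \emph{Israel J. Math.} 229 (2019).

\bibitem{Rei} M.~Reid, Decomposition of toric morphisms, in \emph{Arithmetic and geometry II}, Birkh\"auser, 1983.

\bibitem{Rit1} A.F.~Ritter, Topological quantum field theory structure on symplectic cohomology, \emph{J. Topol.} 6 (2013).

\bibitem{Rit2} A.F.~Ritter, Floer theory for negative line bundles via Gromov--Witten invariants, \emph{Adv. Math.} 262 (2014).

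\bibitem{RZ} A.F.~Ritter, F.~\v Zivanovi\'c, Filtrations on equivariant quantum cohomology and Hilbert--Poincar\'e series, arXiv:2410.17237; Quantum cohomology and Floer invariants of semiprojective toric manifolds, arXiv:2501.09011.

\bibitem{Sei1} P.~Seidel, $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{Sei2} P.~Seidel, Connections on equivariant Hamiltonian Floer cohomology, \emph{Comment. Math. Helv.} 93 (2018).

\bibitem{Sti} J.~Stienstra, Resonant hypergeometric systems and mirror symmetry, in \emph{Integrable systems and algebraic geometry}, World Scientific, 1998.

\end{thebibliography}

\end{document}
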